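\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\den}{\operatorname{den}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Specializability and Normality]{Specializability and Normality in
Continued Fractions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

The partial quotients of almost every real number obey the statistical laws
of Gauss--Kuzmin, Khinchin, and L\'evy. The published examples known to us of
individual numbers that obey them were all manufactured for the purpose. In
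this paper we prove all three laws for some classical constants, such as the
sum of the reciprocals of the Fermat numbers,
$$
\sum_{n=0}^\infty\frac{1}{2^{2^n}+1}=[0,1,1,2,9,1,3,5,1,2,1,\dots],
$$
and the Kellogg--Curtiss constant
$$
1+\frac12+\frac16+\frac1{42}+\frac1{1806}+\cdots=1.69103\ldots.
$$

Both come from series $\sum 1/f^n(b)$, where $f^n$ is the $n$-th iterate of a
polynomial $f\in\Z[x]$. Cohn \cite{cohn} found all $f$ for which the continued
fraction of $\sum 1/f^n(x)$ is \emph{specializable}, meaning that it can be
written with partial quotients in $\Z[x]$. For these $f$ the expansion of the
real number can be written down. He observed that in some other cases, such as
the Chebyshev series
$$
\sum_{n=0}^\infty\frac{1}{T_{3^n}(2)}
=[0,1,1,5,1,414,1,2,4,280903,1,3,3,207,2,5,1,\dots],
$$
a symmetry begins and then disintegrates, and he asked for an explanation. We
shall see that the symmetry persists forever, but that it is realized by
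rational matrices instead of integral ones. Their denominators accumulate, and
this forces the partial quotients to have the statistics of a random number.

To state the results, let $\xi=[a_0,a_1,a_2,\dots]$ be irrational, with
convergents $p_n/q_n$, and put $\alpha_n=[0,a_{n+1},a_{n+2},\dots]$. We call
$\xi$ \emph{normal} if the $\alpha_n$ are equidistributed in $[0,1]$ for the
Gauss measure $d\alpha/((1+\alpha)\log2)$. Equivalently, every finite word
occurs among the partial quotients with the frequency it has for almost every
real number. The laws of Khinchin and L\'evy are the statements
\begin{equation}\label{KL}
(a_1a_2\cdots a_n)^{1/n}\to 2.68545\ldots
\qquad\text{and}\qquad
\frac{\log q_n}{n}\to\frac{\pi^2}{12\log 2},
\end{equation}
where the first limit is Khinchin's constant. We write $v_p$ for the $p$-adic
valuation.

\begin{thm}\label{main}
Let $\lambda$ be an integer other than $0$ and $-1$. Let $x_0,x_1,\dots$ be
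non-zero integers such that $|x_n|\to\infty$ and
$$
x_{n+1}=\lambda x_n+g_nx_n^2\qquad\text{with } g_n\in\Z .
$$
Suppose that $\limsup_n v_{p_*}(g_n)<\infty$ for some prime
$p_*\nmid\lambda$. Then $\xi=\sum_{n\ge0}1/x_n$ is normal. If moreover
$\log|x_n|=O(2^n)$, then $\xi$ satisfies \eqref{KL}.
\end{thm}

For polynomials without constant term, this shows that specializability is the
only obstruction to normality.

\begin{thm}\label{dichotomy}
Let $f\in\Z[x]$ have degree at least $2$, with $f(0)=0$, and let $b$ be an
integer with infinite orbit under $f$. The following are equivalent:
\begin{enumerate}
\item The number $\sum_{n\ge0}1/f^n(b)$ is normal.
\item The continued fraction of $\sum_{n\ge0}1/f^n(x)$ is not specializable.
\item $f'(0)\ne0,-1$.
\end{enumerate}
If they hold and $f$ is quadratic, then the number satisfies \eqref{KL}.
\end{thm}

The proof takes place on the modular surface. In \S\ref{fold} we cut the
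geodesic leading to $\xi$ into exponentially many copies of a few segments,
each moved by a matrix in $\SL_2(\Q)$. Choosing a copy at random makes this
matrix a random product, whose denominators involve infinitely many primes. We
study these products in \S\ref{random}, and show in \S\ref{cusp} that they keep
the copies out of the cusp. In \S\ref{rigid} we show that a limit of such
averages satisfies the hypotheses of Lindenstrauss's measure classification
theorem \cite{lind}. The two theorems are deduced in \S\ref{normality} and
\S\ref{spec}.

Folded continued fractions go back to Mend\`es France, Kmo\v sek, and Shallit;
see \cite{shallit,vdp,cohn}. For constructions of normal continued fractions,
see \cite{aks,by}. Golomb \cite{golomb} proved that the Fermat sum is
irrational, and Coons \cite{coons} that its irrationality exponent is $2$. The
denominators in our matrices have been seen, for $\lambda=-2$, in the Hankel
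determinants of \cite{fks}. Measure rigidity was applied to continued fractions
by Einsiedler, Fishman, and Shapira \cite{efs}, Hecke neighbors by Aka and
Shapira \cite{as}, and random walks by Simmons and Weiss \cite{sw}. Our
\S\ref{rigid} follows the plan of the proof of arithmetic quantum unique
ergodicity, and Lemma~\ref{tube} is a version of the counting argument of
Bourgain and Lindenstrauss \cite{bl}. The use of operator norms in
\S\ref{random} goes back to Kesten \cite{kesten}, and the passage from growth
of vectors to recurrence in \S\ref{cusp} to Eskin and Margulis \cite{em}.

\section{A Folding Lemma for Geodesics}\label{fold}

Until \S\ref{spec}, we keep the hypotheses of Theorem~\ref{main}. Constants may
depend on the sequence $(x_n)$, and $C$ and $c$ denote positive constants that
may change from line to line. We consider only indices $n\ge n_0$, where
$n_0\ge1$ is such that $|x_n|\ge2|\lambda|+4$ and $g_n\ne0$ for $n\ge n_0$. Put
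$$
s_n=\sum_{i=0}^n\frac1{x_i},\qquad L_n=\log|x_n|,\qquad \ell_n=\log|g_n|.
$$
Since $\frac12|g_n|x_n^2\le|x_{n+1}|\le2|g_n|x_n^2$, we have
\begin{equation}\label{growth}
|L_{n+1}-2L_n-\ell_n|\le\log2,\qquad L_{n+j}\ge2^{j-1}L_n,\qquad
|\xi-s_n|\le\frac2{|x_{n+1}|}.
\end{equation}

Each $x_n$ divides the next, so the column vector $e_n=(x_ns_n,x_n)^T$ is
integral. Define the unipotent matrix
$$
U_n(t)=I+t\,e_n\,(x_n,\,-x_ns_n).
$$
As a M\"obius transformation, it satisfies
\begin{equation}\label{mobius}
\frac1{U_n(t)z-s_n}=\frac1{z-s_n}+tx_n^2 .
\end{equation}
If $\lambda$ were $0$, we would have $s_{n+1}=U_n(g_n)\infty$, which is the
classical Folding Lemma. To find a substitute, define for $r\ge1$
$$
[r]=1+\lambda+\dots+\lambda^{r-1},\qquad \mu_r=\frac{[r]}{\lambda^{r-1}},
\qquad s_{n,r}=s_{n-1}+\frac{\mu_r}{x_n}.
$$
The integer $[r]$ is non-zero and prime to $\lambda$, with $\log|[r]|\le Cr$.
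Also $\frac12\le\mu_r\le r+1$. We have $s_{n,1}=s_n$ and
$s_{n,r+1}=s_n+\mu_r/(\lambda x_n)$, so \eqref{mobius} gives
$$
s_{n+1,r}=U_n(g_n/\mu_r)\,s_{n,r+1}.
$$

We now extend this identity to geodesics in the upper half plane. We identify a
geodesic segment with a measure on the unit tangent bundle, namely arc length
averaged over the two orientations. For finite measures $R$ and $R'$, we write
$R=R'+O(E)$ if $|R(\varphi)-R'(\varphi)|=O(E)$ for every function $\varphi$
that is bounded by $1$ and is $1$-Lipschitz for a fixed invariant Riemannian
metric. This relation is preserved by $\SL_2(\R)$. If the endpoints of two
segments $R$ and $R'$ are within distance $d$ of each other, then
$R=R'+O(1+d)$, since the segments approach each other exponentially fast away
from their ends.

Let $V(u;y,y')$ be the segment from $u+iy$ to $u+iy'$, and put
$$
R_{n,r}=V\bigl(s_{n,r};\,|x_n|^{-1},\,x_n^{-2}\bigr),\qquad
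D_n=V\bigl(s_n;\,x_n^{-2},\,|g_n|^{-1}x_n^{-2}\bigr).
$$
Their lengths are $L_n$ and $\ell_n$. By \eqref{growth},
\begin{equation}\label{ray}
V\bigl(\xi;\,|x_n|^{-1},\,|x_{n+1}|^{-1}\bigr)=R_{n,1}+D_n+O(1).
\end{equation}

\begin{prop}\label{folding}
For all $n$ and $r$,
$$
R_{n+1,r}=U_n(g_n/\mu_r)\bigl(D_n+R_{n,1}+R_{n,r+1}\bigr)+O(r).
$$
\end{prop}

\begin{proof}
The isometry $\Psi(z)=-1/(z-s_n)$ conjugates $U_n(t)$ to translation by
$-tx_n^2$. For real $\kappa\ne0$ and $0<y\le1$, the hyperbolic distance between
$-1/(\kappa+iy)$ and $-1/\kappa+iy$ is $O(1+|\log|\kappa||)$. After scaling, we
get for $|x|\ge1$
\begin{equation}\label{invert}
\Psi V\bigl(s_n+\kappa/x;\,|x|^{-1},\,x^{-2}\bigr)
=V(-x/\kappa;\,|x|,\,1)+O\bigl(1+|\log|\kappa||\bigr).
\end{equation}
Take $\kappa=\mu_r$ and $x=x_{n+1}$, and translate by $g_nx_n^2/\mu_r$. This
gives
$$
\Psi\,U_n(g_n/\mu_r)^{-1}R_{n+1,r}
=V(-\lambda x_n/\mu_r;\,|x_{n+1}|,\,1)+O(r).
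$$
Cut the segment on the right at height $|x_n|$. By \eqref{invert} with
$\kappa=\mu_r/\lambda$ and $x=x_n$, the lower part is $\Psi R_{n,r+1}+O(r)$.
The endpoints of the upper part are at bounded distance from those of
$V(0;|g_n|x_n^2,|x_n|)=\Psi(D_n+R_{n,1})$.
\end{proof}

Each use of the proposition replaces one segment $R$ by two. It is convenient
to record the choice between them by a coin toss. \emph{Mark} each integer
independently with probability $\frac12$. Given $J$ and $i<J$, let $r_i$ be the
least $r\ge1$ such that $i+r$ is marked or equals $J$. The probability that
$r_i=r$ is at most $2^{1-r}$. For $n\le J$, put
$$
\gamma(n,J)=U_{J-1}(g_{J-1}/\mu_{r_{J-1}})\cdots
U_{n+1}(g_{n+1}/\mu_{r_{n+1}})\,U_n(g_n/\mu_{r_n})\in\SL_2(\Q).
$$
This depends only on the marks strictly between $n$ and $J$. We call $n$, $J$,
and the marked integers between them \emph{stops}. If $i$ is a stop, then
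\begin{equation}\label{cocycle}
\gamma(n,J)=\gamma(i,J)\,\gamma(n,i).
\end{equation}
Now $r_{J-1}=1$, and $r_{n-1}$ is $1$ or $r_n+1$ according as $n$ is marked or
not. Hence iterating Proposition~\ref{folding} gives the following.

\begin{cor}\label{expansion}
For $m<J$,
$$
R_{J,1}=2^{J-m}\,\E\bigl[\gamma(m,J)R_{m,r_{m-1}}\bigr]
+\sum_{n=m}^{J-1}2^{J-n-1}\,\E\bigl[\gamma(n,J)D_n\bigr]+O(2^{J-m}).
$$
\end{cor}

\section{Random Products}\label{random}

For a vector or matrix over $\Q_p$, let $|\cdot|_p$ be the largest absolute
value of an entry. For $\gamma\in\SL_2(\Q)$, the common denominator of the
entries is $\den\gamma=\prod_p|\gamma|_p$, and $|\gamma^{-1}|_p=|\gamma|_p$. For
a non-zero $w\in\Q^2$, put $\|w\|=\prod_p|w|_p$, so that $\|w\|w$ is a
primitive integer vector.

Write $k=J-n$. We say that an event holds \emph{overwhelmingly} if it fails
with probability at most $C\exp(-k^c)$. Here $C$ and $c$ may depend on auxiliary
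parameters such as a prime or a number $\varepsilon$, but not on $n$, $J$, or
the vector $w$. The goal of this section is the following proposition.

\begin{prop}\label{products}
There are constants $c_1>0$ and $\theta_0<1$ such that $\gamma=\gamma(n,J)$ has
these properties.
\begin{enumerate}
\item[(a)] Always $\den\gamma\le e^{Ck^2}$, and overwhelmingly
$\den\gamma\le e^{Ck}$.
\item[(b)] For each $\varepsilon>0$ there is a finite set $S$ of primes such
that overwhelmingly $\prod_{p\notin S}|\gamma|_p\le e^{\varepsilon k}$.
\item[(c)] Each value of the coset $\SL_2(\Z)\gamma$ has probability at most
$C\theta_0^k$.
\item[(d)] For each non-zero $w\in\Q^2$, overwhelmingly
$\|\gamma w\|\ge e^{c_1k}\|w\|$.
\end{enumerate}
\end{prop}

We begin with a concentration estimate.

\begin{lem}\label{conc}
Let $\varepsilon>0$, and let $\phi_i$ be functions with $0\le\phi_i(r)\le Br$.
Overwhelmingly, with constants depending only on $B$ and $\varepsilon$, we have
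$r_i\le k^{1/10}$ for $n\le i<J$, and
$$
\sum_{i=n}^{J-1}\phi_i(r_i)\le\sum_{i=n}^{J-1}\sum_{r\ge1}2^{1-r}\phi_i(r)
+\varepsilon k .
$$
\end{lem}

\begin{proof}
The first assertion fails with probability at most $k2^{1-k^{1/10}}$. We may
therefore replace $\phi_i(r)$ by $0$ for $r>k^{1/10}$. Changing one mark then
changes the left side by at most $Bk^{1/5}$. By the bounded differences
inequality \cite{mcd}, the left side exceeds its mean by $\varepsilon k$ with
probability at most $\exp(-2\varepsilon^2k^{3/5}/B^2)$.
\end{proof}

Let $\mathcal T_p$ be the vertex set of the tree of $\SL_2(\Q_p)$ (see
\cite{serre}), and let $o$ be the class of $\Z_p^2$. Then
$d(o,\gamma o)=2\log_p|\gamma|_p$. A non-zero vector $w$ determines a ray from
$o$; when $|w|_p=1$, its vertices are the classes of $\Z_pw+p^j\Z_p^2$. If
$\rho$ is the length of the intersection of this ray with the path from $o$ to
$\gamma^{-1}o$, then
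\begin{equation}\label{busemann}
\log_p\frac{|\gamma w|_p}{|w|_p}=\frac12\,d(o,\gamma^{-1}o)-\rho .
\end{equation}
(By the Cartan decomposition, it is enough to check this for diagonal
$\gamma$.) The group acts unitarily on $\ell^2(\mathcal T_p)$.

\begin{lem}\label{pingpong}
Let $a,b\in\SL_2(\Q_p)$ be unipotent, with $|4(\tr ab-2)|_p>1$. Then the
operator $1+a+b$ on $\ell^2(\mathcal T_p)$ has norm at most
$(9-\frac1{400})^{1/2}$.
\end{lem}

\begin{proof}
Since $\tr a^2b^2-2=4(\tr ab-2)$ is not integral, the subtrees fixed by $a^2$
and $b^2$ are disjoint. Removing an edge between them splits $\mathcal T_p$
into two parts $\mathcal A$ and $\mathcal B$, containing the first and second
subtree respectively. Let $y$ be the end of that edge in $\mathcal B$, and let
$z\in\mathcal A$ be fixed by $a$. Then $\mathcal B$ consists of the vertices
whose path to $z$ contains $y$. The vertices $y$, $ay$, $a^2y$ are distinct and
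equidistant from $z$, so $\mathcal B$, $a\mathcal B$, $a^2\mathcal B$ are
disjoint.

Suppose that a unit vector $F$ is moved at most $\frac1{20}$ by both $a$ and
$b$. Then its restriction to $\mathcal B$ has norm at most
$3^{-1/2}+\frac1{10}<2^{-1/2}$. The same holds for $\mathcal A$, which is
impossible. The lemma now follows from the identity
$$
\|F+aF+bF\|_2^2=9-\|F-aF\|_2^2-\|F-bF\|_2^2-\|aF-bF\|_2^2 . \qedhere
$$
\end{proof}

Fix a prime $p\nmid\lambda$ and an integer $N\ge1$. Once $p$ divides some
$x_i$, the valuation $v_p(x_i)$ stays constant. We can therefore choose an
integer $A\ge N$ with
$$
A\ge v_p(x_i)+v_p([r])\qquad\text{for all $i$ and all $r\le N$}.
$$
Call $i$ \emph{active} if $v_p(g_i)\le A$. Call $i$ a \emph{pivot} if it is
active and one of $i+1,\dots,i+N$ is active too. These notions do not depend on
the marks.

\begin{lem}\label{atoms}
There are $C$ and $\theta<1$, depending on $p$, $N$, and $A$, with the following
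property. If $[n,J)$ contains $P$ pivots, then for each vertex $z$ the
probability that $\gamma(n,J)^{-1}o=z$ is at most $C\theta^P$.
\end{lem}

\begin{proof}
As $p\nmid\lambda$, there is $K\ge2$ with $v_p([K])>4A+2$. Put $W=N+K$. Let $i$
be a pivot, and let $j$ be the next active index. Consider three markings of
the integers between $i$ and $i+W$. In the first, all are marked except
$j+2,\dots,j+K-1$. The second differs from the first by unmarking $i+1$, which
changes only $r_i$, from $1$ to $2$. The third differs from the first by
unmarking $j+1$, which changes only $r_j$, from $1$ to $K$. The three values of
$\gamma(i,i+W)$ therefore have the form $Z_1Z_2$, $Z_1aZ_2$, and $Z_1bZ_2$,
where
$$
a=YU_i(t)Y^{-1},\qquad b=U_j(t'),\qquad
Y=U_{j-1}(g_{j-1})\cdots U_{i+1}(g_{i+1}),
$$
with $t=g_i(\mu_2^{-1}-1)=-g_i/(1+\lambda)$ and $t'=g_j(\mu_K^{-1}-1)$. Direct
computation gives
$$
\tr ab-2=-tt'\Delta^2,\qquad \Delta=\det(Ye_i,e_j).
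$$
The indices $l$ with $i<l<j$ are not active. Modulo $p^{A+1}$, we thus have
$Y\equiv I$ and $x_{l+1}/x_l\equiv\lambda$, so
$$
\Delta\equiv\det(e_i,e_j)=-x_i\sum_{l=i+1}^j\frac{x_j}{x_l}\equiv-x_i\,[j-i].
$$
Hence $v_p(\Delta)\le A$, and $v_p(4tt'\Delta^2)\le 4A+2-v_p([K])<0$. By
Lemma~\ref{pingpong}, the operator $\E\,\gamma(i,i+W)$ on
$\ell^2(\mathcal T_p)$ has norm at most some $\kappa<1$ depending only on $W$.

The interval $[n,J]$ contains $h\ge(P-W)/(W+1)$ disjoint windows $[i,i+W]$ that
begin at pivots. Call a window closed if both its ends are marked. The windows
are closed independently, each with probability $\frac14$. Condition on all the
marks except those interior to closed windows. By \eqref{cocycle},
$\gamma(n,J)$ becomes a product of fixed matrices and of independent factors
$\gamma(i,i+W)$, one for each closed window. It follows that the operator
$\E\,\gamma(n,J)$ has norm at most $((3+\kappa)/4)^h$. The probability in
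question is one of its matrix entries.
\end{proof}

The next lemma shows that no prime can contract a given vector by much, however
divisible the $g_i$ may be.

\begin{lem}\label{overlap}
Let $p$ be any prime and $\varepsilon>0$. For each $w\ne0$, the number $\rho$ in
\eqref{busemann} for $\gamma=\gamma(n,J)$ is overwhelmingly at most
$\varepsilon k$.
\end{lem}

\begin{proof}
If $p\mid\lambda$, then $\gamma$ fixes $o$. Suppose that $p\nmid\lambda$, and put
$o_i=\gamma(n,i)^{-1}o$. For stops $i<j$,
\begin{equation}\label{steps}
d(o_i,o_j)\le2\sum_{l=i}^{j-1}\bigl(v_p([r_l])-v_p(g_l)\bigr)_+ .
\end{equation}
By Lemma~\ref{conc}, overwhelmingly this is at most $Ck^{1/5}$ for all pairs of
consecutive stops.

Let $N$ be large, and define pivots as above. Let $i_*\le J$ be maximal such
that $[n,i_*)$ contains at most $k/N$ pivots. Then $[n,i_*)$ contains at most
$2k/N+1$ active indices, so
$$
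2\sum_{l=n}^{i_*-1}\sum_{r\ge1}2^{1-r}\bigl(v_p([r])-v_p(g_l)\bigr)_+
\le C\Bigl(\frac{2k}N+1\Bigr)+2k\sum_{r\ge1}2^{1-r}\bigl(v_p([r])-N\bigr)_+ ,
$$
with $C$ independent of $N$. Fix $N$ so that this is at most
$\varepsilon k/4+C$. By \eqref{steps} and Lemma~\ref{conc}, overwhelmingly
$d(o,o_i)\le\varepsilon k/2$ for all stops $i\le i_*$.

Assume these two events, and suppose that $\rho>\varepsilon k$. Let $z$ be the
vertex at distance $\lfloor\varepsilon k\rfloor$ from $o$ on the ray of $w$. It
lies on the path from $o$ to $o_J$. Since we are in a tree, it is within
$Ck^{1/5}$ of $o_i$ for some stop $i$, and $i>i_*$ if $k$ is large. There are at
most $k$ choices for $i$ and $\exp(Ck^{1/5})$ for $o_i$. By Lemma~\ref{atoms},
each has probability at most $C\theta^{k/N}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{products}]
The denominator of $\gamma$ divides $\prod_{i=n}^{J-1}[r_i]$. Thus (a) follows
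from $r_i\le k$ and Lemma~\ref{conc}. So does (b), because
$\sum_r2^{1-r}\sum_{p\notin S}v_p([r])\log p$ tends to $0$ as $S$ grows.

For $p=p_*$ and $N=1$, we can take $A$ so large that every index is a pivot. The
coset $\SL_2(\Z)\gamma$ determines $\gamma^{-1}o$, so Lemma~\ref{atoms} gives
(c). Summing the same bound over a ball in $\mathcal T_{p_*}$, we find $c_1>0$
such that overwhelmingly $d(o,\gamma^{-1}o)\ge8c_1k$. By \eqref{busemann} and
Lemma~\ref{overlap}, overwhelmingly
$$
|\gamma w|_{p_*}\ge p_*^{3c_1k}|w|_{p_*}\ge e^{2c_1k}|w|_{p_*}.
$$
Take $S\ni p_*$ as in (b), with $\varepsilon=c_1/2$. Since
$|\gamma w|_p\ge|w|_p/|\gamma|_p$, the primes outside $S$ overwhelmingly cost at
most a factor $e^{c_1k/2}$. By \eqref{busemann} and Lemma~\ref{overlap}, the
same is true of the finitely many primes in $S\setminus\{p_*\}$. This
proves (d).
\end{proof}

\section{Staying Out of the Cusp}\label{cusp}

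Let $G=\SL_2(\R)$, $\Gamma=\SL_2(\Z)$, and $X=\Gamma\backslash G$, the unit
tangent bundle of the modular surface. We identify $\Gamma h$ with the lattice
$h^{-1}\Z^2$. If its shortest non-zero vector has Euclidean length $s$, put
$\hgt(h)=\max(0,-\log s)$. The sets $X_H=\{\hgt\le H\}$ are compact and exhaust
$X$. If $h$ maps $i$ to $z$, then the vector $h^{-1}(P,Q)^T$ has squared length
$|P-Qz|^2/\operatorname{Im}z$. We have
\begin{equation}\label{height}
\hgt(h)\le\tfrac12|\log\operatorname{Im}z|,\qquad
|\hgt(\gamma h)-\hgt(h)|\le\log\den\gamma\quad(\gamma\in\SL_2(\Q)).
\end{equation}

\begin{prop}\label{tight}
For each $\eta>0$ there is an $H$ with the following property. If $n\le J$ and
$h\in G$ satisfies $\hgt(h)\le c_1(J-n)$, then $\Gamma\gamma(n,J)h\in X_H$ with
probability at least $1-\eta$.
\end{prop}

\begin{proof}
Let $\pi(k,u)$ be the supremum, over $n$ and $w$, of the probability that
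$\|\gamma(n,n+k)w\|<e^u\|w\|$. By Proposition~\ref{products},
\begin{equation}\label{pi}
\pi(k,u)\le C\exp(-k^c)\ \text{ if }u\le c_1k,\qquad
\pi(k,u)=0\ \text{ if }u\le-Ck^2.
\end{equation}

Define the length of a line $\Q w$ at time $i$ to be
$|h^{-1}w|\cdot\|\gamma(n,i)w\|$. These are exactly the lengths of the primitive
vectors of the lattice $\Gamma\gamma(n,i)h$. That lattice has covolume $1$, so
at any given time at most one line has length less than $1$.

Suppose that $\hgt(\gamma(n,J)h)>H\ge0$. Some line has length less than $e^{-H}$
at time $J$. Let $i$ be the first stop at which its length is less than $1$. The
line is then determined by $\gamma(n,i)$. If $i=n$, its length at time $n$ is at
least $e^{-c_1k}$, where $k=J-n$. Otherwise, let $i-r$ be the previous stop. The
length at time $i$ is then at least $1/\den\gamma(i-r,i)\ge e^{-Cr^2}$.

For given $i$ and $r$, the event that $i-r$ and $i$ are consecutive stops has
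probability at most $2^{1-r}$. This event and $\gamma(n,i)$ are jointly
independent of $\gamma(i,J)$. Therefore the probability that
$\hgt(\gamma(n,J)h)>H$ is at most
$$
\pi(k,c_1k-H)+\sum_{r\ge1}2^{1-r}\sum_{j\ge0}\pi(j,Cr^2-H).
$$
By \eqref{pi}, the first term tends to $0$ as $H\to\infty$, uniformly in $k$.
When $H=0$ the inner sum is $O(r^2)$, so the double sum converges. Each of its
terms decreases to $0$ as $H\to\infty$, and hence so does the double sum.
\end{proof}

\section{Measure Rigidity}\label{rigid}

The geodesic flow $\Phi^t$ on $X$ is right multiplication by
$\operatorname{diag}(e^{-t/2},e^{t/2})$. It is ergodic for the $G$-invariant
probability measure $\vol$. Limits of measures on $X$ are taken against
continuous functions of compact support, so mass may be lost.

Let $Q\ge2$ be an integer. A measure $\nu$ on $X$ is \emph{$Q$-recurrent} if,
for each Borel set $B$ and $\nu$-almost every $\Gamma h\in B$, there are
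infinitely many cosets $\Gamma\gamma\subset\SL_2(\Z[1/Q])$ with
$\Gamma\gamma h\in B$. We use the following result.

\begin{thm}[Lindenstrauss]\label{lindenstrauss}
Let $\nu$ be a probability measure on $X$ that is invariant under the geodesic
flow and $Q$-recurrent. If almost all of its ergodic components have positive
entropy, then $\nu=\vol$.
\end{thm}

This is \cite[Theorem 1.1]{lind} for the group
$G\times\prod_{p\mid Q}\SL_2(\Q_p)$, the lattice $\SL_2(\Z[1/Q])$, and the
compact subgroup $\prod_{p\mid Q}\SL_2(\Z_p)$. The double quotient is $X$, by
strong approximation.

Fix $Q$ and $\theta<1$. Call a probability measure on $X$ \emph{$k$-spread} if it
is the law of $\Gamma\gamma h$, where $h\in G$ is fixed, $\gamma\in\SL_2(\Q)$ is
random, $Q^k\gamma$ is integral, and each value of the coset $\Gamma\gamma$ has
probability at most $\theta^k$. Call a sequence $(\nu_J)$ of measures of bounded
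mass \emph{diffuse} if there are $Q$ and $\theta$ for which the following holds.
Given $\eta>0$, for each sufficiently large $k$ and then all sufficiently large
$J$, the measure $\nu_J$ is the sum of a measure of mass at most $\eta$ and a
positive superposition of $k$-spread measures.

\begin{prop}\label{criterion}
If a limit point of a diffuse sequence is invariant under the geodesic flow,
then it is a multiple of $\vol$.
\end{prop}

To prove this, we count returns. For $O\subset X$, let $N_k(O)$ be the maximum,
over $\Gamma h\in O$, of the number of cosets $\Gamma\gamma\subset\SL_2(\Q)$ with
$Q^{2k}\gamma$ integral and $\Gamma\gamma h\in O$. A $k$-spread measure gives $O$
mass at most $\theta^kN_k(O)$. Hence if $\nu$ is a limit point of a diffuse
sequence, $\eta>0$, and $k$ is large, then every finite family of open sets
$O_j$ satisfies
\begin{equation}\label{open}
\nu\Bigl(\bigcup_jO_j\Bigr)\le\eta+C\theta^k\sum_jN_k(O_j).
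\end{equation}
The \emph{tube} of width $\delta$ about a point $y\in X$ is the open set
$$
\{yu: u\in G,\ |u_{11}|,|u_{22}|<2,\ |u_{12}|,|u_{21}|<\delta\}.
$$

\begin{lem}\label{tube}
Let $\Omega\subset X$ be compact. There is a $C$ such that for large $k$, every
tube $O$ of width $\delta\le Q^{-6k}$ about a point of $\Omega$ has
$N_k(O)\le k^C$.
\end{lem}

\begin{proof}
Put $q=Q^{2k}$, and let $\Gamma h_0$ be the center of the tube, with $h_0$ in a
fixed compact set. Write the given point of $O$ as $\Gamma h$ with $h=h_0u$, as
in the definition. Each coset to be counted has a representative $\gamma$ such
that $h_0^{-1}\gamma h_0$ has diagonal entries $O(1)$ and off-diagonal entries
$O(\delta)$. For two such matrices, the entries of
$\gamma_1\gamma_2-\gamma_2\gamma_1$ are $O(\delta)$ and lie in $q^{-2}\Z$. Since
$\delta\le q^{-3}$, they vanish. Similarly, a representative with trace $\pm2$ is
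$\pm I+O(\delta)$, and so equals $\pm I$.

We may suppose that some representative $\gamma_0$ is not scalar. Then all of
them lie in $\Q[\gamma_0]$, which is a quadratic field or $\Q\times\Q$. Each
$q\gamma$ lies in the maximal order and has norm $q^2$. It generates one of at
most $\prod_{p\mid Q}(2v_p(q)+1)^2$ ideals dividing $q^2$. Two that generate the
same ideal differ by a unit of norm $1$ and bounded trace, and the number of
such units is bounded.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{criterion}]
We may assume that the limit $\nu$ is non-zero, and rescale to make it a
probability measure. We check the hypotheses of Theorem~\ref{lindenstrauss}.

Suppose that $\nu$ is not $Q$-recurrent. Then there are a compact set $B$ with
$\nu(B)>0$ and an integer $N$ such that each point of $B$ returns to $B$ under at
most $N$ cosets. For a given $k$ only finitely many cosets matter, so by
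compactness $B$ has an open neighborhood $O$ with $N_k(O)\le N$. Now
\eqref{open} gives $\nu(B)\le\eta+CN\theta^k$, which is false for small $\eta$
and large $k$.

Next suppose that the ergodic components of entropy zero fill an invariant set
$Z$ of measure $4\eta>0$. Let $0<\varepsilon<\frac12$, and choose a compact
$\Omega$ with $\nu(X\setminus\Omega)<\varepsilon\eta$. Let
$\mathcal U(\tau)\subset G$ consist of the matrices whose entries are within
$\tau$ of those of $I$. Choose $\tau<\frac1{10}$ such that $u\mapsto yu$ is
injective on $\mathcal U(3\tau)$ for all $y\in\Omega$. Partition $X$ into
$X\setminus\Omega$ and finitely many sets $P_j\subset y_j\,\mathcal U(\tau/10)$.
Refine this partition by $\Phi^t$ for the integers $|t|\le T$. Call $t$ a
\emph{bad time} for an atom of the refinement if the atom lies outside $\Omega$
at time $t$.

The refinement has entropy $o(T)$ for the normalized restriction of $\nu$ to
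$Z$. So $e^{\varepsilon T}$ atoms cover all of $Z$ but a set of measure $o(1)$.
By Markov's inequality, the atoms with more than $3\varepsilon T$ bad times have
total measure at most $\eta$. Thus for large $T$, there are at most
$e^{\varepsilon T}$ atoms, contained in $\Omega$ and with at most
$3\varepsilon T$ bad times each, whose union has measure at least $2\eta$.

We claim that each of them is covered by $13^{3\varepsilon T}$ tubes of width
$e^{-T}$ about points of $\Omega$. Let $y_ju$ and $y_ju'$ lie in the atom, with
$u,u'\in\mathcal U(\tau/10)$, and put $\beta(u)=u_{12}/u_{22}$. The displacement
$u^{-1}u'$ lies in $\mathcal U(\tau)$, and its upper right entry is
$u_{22}u'_{22}(\beta(u')-\beta(u))$. The flow multiplies this entry by $e^t$ and
the lower left entry by $e^{-t}$. Suppose that the upper right entry first
exceeds $\tau$ in absolute value at an integer time $t\le T$. The displacement is
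then in $\mathcal U(3\tau)\setminus\mathcal U(\tau)$, so the two points are not
in a common $P_{j'}$, and $t$ is bad. Consequently, either
$|\beta(u)-\beta(u')|\le2\tau e^{-T}$, or
$$
\tfrac12\tau e^{-t}\le|\beta(u)-\beta(u')|\le6\tau e^{-t}
\quad\text{for some bad }t>0 .
$$
Go through the positive bad times in increasing order. At each, cut every part
of the atom into $13$ parts according to the value of $\beta$, so as to rule out
that $t$. Then do the same for the negative bad times, using $u_{21}/u_{11}$.
Each final part lies in the tube of width $e^{-T}$ about any of its points. This
proves the claim.

Take $T=\lceil6k\log Q\rceil$. By \eqref{open} and Lemma~\ref{tube},
$$
2\eta\le\eta+C\theta^kk^Ce^{\varepsilon T}13^{3\varepsilon T}.
$$
If $\varepsilon$ was chosen small in terms of $Q$ and $\theta$, this fails for
large $k$.
\end{proof}

\section{Normality}\label{normality}

From now on we project all segments to $X$. For large $J$, let $m=m(J)$ be the
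largest index with $L_m\le c_1J/8$, and put
$$
M_J=2^{J-m}J .
$$
By \eqref{growth}, $m\to\infty$ and $m=O(\log J)$. Also, $2^{m(J)-m(n)}\le4J/n$
for large $n\le J$. Hence
\begin{equation}\label{M}
M_{J-1}\ge M_J/4,\qquad M_n\le4\cdot2^{n-J}M_J .
\end{equation}
When the $g_n$ are large, $R_{J,1}$ spends almost all of its length in the cusp.
The next proposition shows that $M_J$ is the order of magnitude of the rest.

\begin{prop}\label{equi}
There are constants $0<c_2\le c_3$ such that the measures $R_{J,1}/M_J$ are
bounded on compact sets, and each of their limit points is $t\vol$ with
$c_2\le t\le c_3$.
\end{prop}

\begin{proof}
We first shorten the segments $D_n$ in Corollary~\ref{expansion}. Let $B\ge c_1$
be a large constant, and let $D_n'$ be the upper part of $D_n$, of length
$\min(\ell_n,BJ)$. At distance $t$ from the top of $D_n$, the lattice vector
given by $e_n$ has length $e^{-t/2}$. By \eqref{height} and
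Proposition~\ref{products}(a), the expected length of $\gamma(n,J)(D_n-D_n')$ in
$X_H$ is therefore at most
$$
\E\bigl(2H+2\log\den\gamma(n,J)-BJ\bigr)_+\le2H+O(1).
$$
Since $2^{J-m}=o(M_J)$, the difference between $R_{J,1}/M_J$ and
$$
\nu_J=\frac1J\,\E\bigl[\gamma(m,J)R_{m,r_{m-1}}\bigr]
+\frac1J\sum_{n=m}^{J-1}2^{m-n-1}\,\E\bigl[\gamma(n,J)D_n'\bigr]
$$
tends to $0$. The mass of $\nu_J$ is at most $c_3=c_1+B$. Its limit points are
invariant under the flow, because $R_{J,1}$ is the average of two orbit segments
and $M_J\to\infty$.

Next we bound the surviving mass from below. In the first term of $\nu_J$,
condition on the first stop $i>m$ and on whether $m$ is marked. Then
$\gamma(m,i)R_{m,r_{m-1}}$ is a fixed segment, on which
$\hgt\le L_m+C(i-m)^2$. With probability $1-o(1)$ this bound is at most
$c_1(J-i)$. By \eqref{cocycle} and Proposition~\ref{tight},
\begin{equation}\label{first}
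\text{a proportion at least $1-\eta-o(1)$ of the first term lies in $X_H$,}
\end{equation}
where $H$ depends only on $\eta$. Proposition~\ref{tight} also applies to the
points of $D_m'$ within distance $c_1J/4$ of its top. Taking $\eta=\frac14$, we
get for large $J$
$$
\nu_J(X_H)\ge\frac{2L_m+\min(\ell_m,c_1J/4)}{4J}.
$$
Since $2L_m+\ell_m\ge L_{m+1}-\log2>c_1J/8-\log2$, this is at least some
$c_2>0$.

By Proposition~\ref{criterion}, it remains to show that $(\nu_J)$ is diffuse.
Choose $\varepsilon>0$ with $\theta_0e^{5\varepsilon}<1$, and take $S\ni p_*$ as
in Proposition~\ref{products}(b). Fix a large $k$. The terms of $\nu_J$ with
$n>J-k$ have mass $o(1)$ as $J\to\infty$. In each of the others, condition on the
first stop $i\ge J-k$ and on the marks up to $i$. Except with probability at most
$2^{-k/2}$, the number $j=J-i$ lies between $k/2$ and $k$. By \eqref{cocycle},
the conditioned term is a superposition of the laws of $\Gamma\gamma h$, where
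$\gamma=\gamma(i,J)$ and $h$ runs over a fixed segment.

Call $\gamma$ good if $\den\gamma\le e^{Cj}$ and
$\prod_{p\notin S}|\gamma|_p\le e^{\varepsilon j}$, as happens overwhelmingly.
Sort the good matrices into classes according to the vertices
$\gamma^{-1}o\in\mathcal T_p$ for $p\notin S$. The number of classes with
$\prod_{p\notin S}|\gamma|_p=q$ is at most $q^2\prod_{p\mid q}(1+1/p)\le q^3$,
so there are at most $e^{4\varepsilon j}$ classes. Discard those of probability
less than $e^{-5\varepsilon j}$. In each remaining class choose a member
$\gamma_0$, and write $\gamma h=(\gamma\gamma_0^{-1})(\gamma_0h)$. The denominator
of $\gamma\gamma_0^{-1}$ is at most $e^{2Ck}$ and involves only primes in $S$. It
therefore divides $Q^k$, for a fixed power $Q$ of $\prod_{p\in S}p$. By
Proposition~\ref{products}(c), each coset $\Gamma\gamma\gamma_0^{-1}$ has
conditional probability at most $C(\theta_0e^{5\varepsilon})^j$, which is at most
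$\theta^k$ for a fixed $\theta<1$. Thus the conditional law of $\Gamma\gamma h$
in each remaining class is $k$-spread. The proportion of the mass discarded tends
to $0$ as $k\to\infty$, so $(\nu_J)$ is diffuse.
\end{proof}

We return to continued fractions by a standard argument, using the compact cross
section that appears in \cite{cc}. Let $\sigma_T$ be arc length, projected to
$X$, on the \emph{oriented} geodesic $\xi+ie^{-t}$ for $0\le t\le T$.

\begin{lem}\label{coding}
Let $\xi$ be real. Suppose that $M(T)\to\infty$, that the measures
$\sigma_T/M(T)$ are bounded on compact sets, and that all their limit points are
positive multiples of $\vol$. Then $\xi$ is normal. If $\sigma_T/T\to\vol$, then
$\xi$ also satisfies \eqref{KL}.
\end{lem}

\begin{proof}
The geodesic does not diverge, so $\xi$ is irrational. The lattice at time $t$
consists of the vectors $(e^{t/2}(P-Q\xi),e^{-t/2}Q)$ with $P,Q\in\Z$. For a
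closed interval $I\subset[0,1]$, let $\Sigma_I$ be the set of lattices with a
basis of the form
$$
(1+\alpha\beta)^{-1/2}(\pm1,\beta),\qquad(1+\alpha\beta)^{-1/2}(\mp\alpha,1),
\qquad\alpha\in I,\quad0\le\beta\le1 .
$$
It is a compact piece of surface transverse to the flow. For large $t$, such a
basis comes from two consecutive convergents \cite[Theorem 172]{hw}. Thus, apart
from finitely many exceptions, our geodesic meets $\Sigma_{[0,1]}$ exactly at the
times
$$
t_n=\log\frac{q_n}{|q_{n-1}\xi-p_{n-1}|}\in[2\log q_n,\,2\log q_n+\log2],
$$
and at time $t_n$ we have $\alpha=\alpha_n$. Since $q_{n+2}\ge2q_n$, a unit
interval contains at most four of these times.

Let $\varphi_I(y)$ be the number of $t\in[0,1]$ with $\Phi^ty\in\Sigma_I$,
truncated at $4$. This function is bounded, has compact support, and is
continuous outside a null set. Moreover,
$$
\sigma_T(\varphi_I)=\#\{n:t_n\le T,\ \alpha_n\in I\}+O(1).
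$$
It follows that $\alpha_n\in I$ with frequency
$\vol(\varphi_I)/\vol(\varphi_{[0,1]})$. Almost every real number is normal and
has $\sigma_T/T\to\vol$, by the ergodic theorem. So this ratio is the Gauss
measure of $I$, and $\xi$ is normal.

If $\sigma_T/T\to\vol$, then $n/t_n\to\vol(\varphi_{[0,1]})$. Hence
$(\log q_n)/n$ has the same limit as for almost every real number. Next,
$\alpha_0\cdots\alpha_{n-1}=|q_{n-1}\xi-p_{n-1}|$, so
$$
\sum_{i=1}^{n}\log a_i=\log q_n+\sum_{i=0}^{n-1}
\log\bigl(\alpha_i\lfloor1/\alpha_i\rfloor\bigr)+O(1).
$$
The function $\log(\alpha\lfloor1/\alpha\rfloor)$ is bounded and continuous almost
everywhere. By normality, the mean of the $\log a_i$ also has the same limit as
for almost every real number.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Given $T$, choose $J$ with $L_J\le T<L_{J+1}$, and put $M(T)=M_J$. Let
$\bar\sigma_T$ be the average of $\sigma_T$ and its reversal. Let
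$\varphi\ge0$ be a Lipschitz function of compact support on $X$. Each $D_n$ runs
straight up the cusp, so $D_n(\varphi)=O(1)$. By \eqref{ray},
$$
R_{J-1,1}(\varphi)-O(1)\le\bar\sigma_T(\varphi)
\le\sum_{n\le J}R_{n,1}(\varphi)+O(J).
$$
By Proposition~\ref{equi} and \eqref{M}, the measures $\bar\sigma_T/M(T)$ are
bounded on compact sets, and their limit points lie between $\frac14c_2\vol$ and
$8c_3\vol$. So each limit point of $\sigma_T/M(T)$ is non-zero, invariant under
the flow, and at most $16c_3\vol$. By ergodicity it is a positive multiple of
$\vol$. Lemma~\ref{coding} shows that $\xi$ is normal.

Now suppose that $L_n=O(2^n)$. By \eqref{growth}, we have $L_n\asymp2^n$ and
$\sum2^{-n}\ell_n<\infty$. Hence $2^{m}\asymp J$, and $M(T)\asymp2^J\asymp T$. The
terms of Corollary~\ref{expansion} involving the $D_n$ have total mass $o(2^J)$.
By \eqref{first}, the probability measures $R_{J,1}/L_J$ are tight. Since
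$\sum_{n\le J}\ell_n=o(2^J)$, it follows from \eqref{ray} that the measures
$\sigma_T/T$ are tight as well. Their limit points are multiples of $\vol$, so
$\sigma_T/T\to\vol$, and Lemma~\ref{coding} gives \eqref{KL}.
\end{proof}

\section{Specializability}\label{spec}

We now apply Theorem~\ref{main} to iterates of a polynomial. Alternating signs
cost nothing extra.

\begin{prop}\label{poly}
Let $f\in\Z[x]$ have degree at least $2$, with $f(0)=0$. Let $b\in\Z$ have
infinite orbit, and let $\epsilon=\pm1$. If $\epsilon f'(0)\ne0,-1$, then
$\sum_{n\ge0}\epsilon^n/f^n(b)$ is normal. If in addition $f$ is quadratic, the
sum satisfies \eqref{KL}.
\end{prop}

\begin{proof}
Write $f(x)=f'(0)x+x^2g(x)$ and $y_n=f^n(b)$. Then $x_n=\epsilon^ny_n$ satisfies
the recurrence of Theorem~\ref{main}, with $\lambda=\epsilon f'(0)$ and
$g_n=\pm g(y_n)$. We need only find the prime $p_*$.

Let $p$ divide some $y_n$, and consider the ratios
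$y_{n+1}/y_n=f'(0)+y_ng(y_n)$. If $p\nmid\lambda$, they are eventually prime to
$p$. If $p\mid\lambda$, then $v_p(y_n)\to\infty$, so their valuation is eventually
$v_p(\lambda)$. As the ratios are unbounded, infinitely many primes must divide
terms of $(y_n)$. Write $g(x)=x^eg_*(x)$ with $g_*(0)\ne0$, and let $p_*$ be one
of these primes that does not divide $\lambda g_*(0)$. For large $n$,
$v_{p_*}(g_n)=e\,v_{p_*}(y_n)$, and this is eventually constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dichotomy}]
By \cite[Theorem 7.12]{cohn}, the series is specializable exactly when $f$
satisfies one of fourteen congruences. Twelve of them force $f(0)=\pm1$, and the
other two are $f\equiv0$ and $f\equiv-x\pmod{x^2}$. Thus (2) and (3) are
equivalent. Proposition~\ref{poly} shows that (3) implies (1), and gives the last
assertion. It remains to see that the sum is not normal when $f'(0)$ is $0$ or
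$-1$.

If $f'(0)=-1$, then \cite[Proposition 7.1]{cohn} gives an expansion whose partial
quotients, at $x=b$, are integers tending to infinity in absolute value. Removing
the signs changes each by at most $2$ and inserts some $1$'s, apart from finitely
many initial terms. So the partial quotient $2$ occurs only finitely often.

If $f'(0)=0$, the classical Folding Lemma applies (see \cite[\S2]{cohn}). The
expansion of each partial sum consists of that of the previous one and its
reversal, with a bounded number of terms changed or inserted. The $n$-th partial
sum therefore has $\asymp2^n$ partial quotients, taking $O(n)$ distinct values. In
every later partial sum, these values account for all but a proportion $O(2^{-n})$
of the partial quotients. For a normal number, any $O(n)$ values omit a proportion
at least $c/n$.
\end{proof}

\begin{cor}
The following numbers are normal and satisfy the laws of Khinchin and L\'evy:
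\begin{enumerate}
\item the sum $\sum_{n\ge0}1/(2^{2^n}+1)$ of the reciprocals of the Fermat numbers;
\item the Kellogg--Curtiss constant;
\item $\sum_{n\ge0}1/(b^{2^n}-1)$ and $\sum_{n\ge0}(-1)^n/(b^{2^n}-1)$, for every
integer $b\ge2$.
\end{enumerate}
The Chebyshev sums $\sum_{n\ge0}1/T_{d^n}(b)$, for odd $d\ge3$ and integers
$b\ge2$, and the Fibonacci sum $\sum_{n\ge0}1/F_{3^n}$, are normal.
\end{cor}

\begin{proof}
For (3), iterate $x^2+2x$ starting from $b-1$. For (2), iterate $x^2+x$ starting
from $1$. The identity
$$
\frac1{y+1}+\frac1{y-1}=\frac2{y-1}-\frac2{y^2-1}
$$
shows that the number in (1) is $2-\sum1/(2^{2^n}-1)$. Its partial quotients
eventually agree, after a shift, with those of the latter sum. Finally, for odd
$d$ we have $T_d(0)=0$ and $T_d'(0)=\pm d$, and $F_{3^n}$ is the $n$-th iterate of
$5x^3-3x$ at $1$.
\end{proof}

The alternating sum in (3) is the period-doubling constant. Its $j$-th digit in
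base $b$ is $1$ if $v_2(j)$ is even and $0$ otherwise. Thus its digits are
produced by an automaton with two states, while its partial quotients are
statistically typical. The alternating version of (2) has $\lambda=-1$. It is
Cahen's constant, whose explicit continued fraction was found by Davison and
Shallit \cite{ds}.

\section{Open Questions}

Several questions remain beyond these methods.
\begin{enumerate}
\item What replaces Theorem~\ref{dichotomy} when $f(0)\ne0$? In particular, is
$\sum1/T_{d^n}(2)$ normal for $d\equiv2\pmod4$? We have no analogue of
Proposition~\ref{folding} in that case.

\item Are the Thue--Morse and paperfolding constants normal? Our argument needs
many parts of the geodesic to be translates of one another by rational matrices
of small denominator, and we do not know whether that happens for them.

\item How fast do the frequencies in Theorem~\ref{main} converge? The use of
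Theorem~\ref{lindenstrauss} gives no rate.
\end{enumerate}

\end{document}
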